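\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Stably non-algebraizable vector bundles]{Stably non-algebraizable vector bundles on a smooth complete toric threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complete toric threefold on which every holomorphic vector bundle, semistable or not, satisfies the Bogomolov inequality. It carries topological vector bundles of every rank $r\geq 2$ which have algebraic $K$-theory class but no holomorphic structure, and motivic vector bundles of every rank $r\geq 3$ which are not algebraic. Thus the algebraization problem for smooth complete varieties and the descent question of Asok, Fasel and Hopkins have negative answers even in the stable range.
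\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is an old problem to decide which topological complex vector bundles on a smooth algebraic variety come from algebraic ones. The Chern classes of such a bundle must be classes of algebraic cycles. On projective surfaces this condition is sufficient by a theorem of Schwarzenberger \cite{Sch}. After the work of Atiyah and Rees \cite{AR} on $\PP^3$, B\u{a}nic\u{a} and Putinar \cite{BP} proved that it is sufficient on every smooth projective threefold. Asok, Fasel and Hopkins \cite{AFH1} showed that it is not sufficient on affine fourfolds, by means of an obstruction that comes from the kernel of the cycle class map.

\smallskip

In \cite{AFH2} the same authors divide the problem into two steps. Every smooth variety $X$ has a \textit{Jouanolou device}, that is, a torsor $p:J\rightarrow X$ under a vector bundle whose total space is affine \cite[Proposition 4.4]{We}. Algebraic vector bundles on $J$ are called \textit{motivic vector bundles} on $X$. The first step is to lift a topological bundle to a motivic one, and the second is to descend the lift along $p$. Whether the second step is always possible is \cite[Question 5.1.1]{AF}, and it is noted in \cite[Remark 3]{AFH2} that no counterexample was known.

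\smallskip

These questions are usually studied in small rank, because on a quasi-projective variety there is no stable obstruction: every algebraic $K$-theory class becomes the class of a vector bundle after adding a trivial bundle, see Remark \ref{rmk-projective}. The goal of this paper is to show that on complete varieties there is a stable obstruction. It appears in dimension three, the first dimension in which a smooth complete variety need not be projective, and on a toric variety, whose cohomology ring is generated by divisors.

\smallskip

More precisely, let $\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2$ be the discriminant of a bundle $E$ of rank $r$. Our main results are the following.

\smallskip
\smallskip\noindent
{\bf Theorem \ref{thm-main}.}
There exist a smooth complete toric threefold $X$ and a class $\alpha\in H^2(X,\Z)$ with the following properties.
\begin{enumerate}
\item Every holomorphic vector bundle $E$ on $X$ satisfies $\Delta(E)\cdot\alpha\geq 0$.
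\item Equality holds if and only if $E\cong L^{\oplus r}$ for a line bundle $L$.
\item The holomorphic vector bundles on $X$ with given rank and Chern classes form a bounded family.
\end{enumerate}

\smallskip\noindent
{\bf Theorem \ref{thm-nonalg}.}
Let $X$ be as above and let $L$ be a nontrivial line bundle on $X$.
\begin{enumerate}
\item For every $r\geq 2$ there is a topological vector bundle of rank $r$ on $X$ with $K$-theory class $r+2-[L]-[L^{-1}]$, and it admits no holomorphic structure.
\item For every Jouanolou device $p:J\rightarrow X$ and every $r\geq 3$ there is an algebraic vector bundle of rank $r$ on $J$ that is not isomorphic to the pullback of a vector bundle on $X$.
\end{enumerate}

\smallskip

The proof is organized as follows. We pull $E$ back to a projective model $Y$ of $X$, with polarization $H$. If the discriminant is negative, then the pullback has a subsheaf that is positive in a strong sense. On the other hand, the pullback is trivial on the curves contracted by $Y\rightarrow X$, so a subsheaf has nonpositive degree on those contracted curves that sweep out a divisor. In Section \ref{sec-criterion} we give a numerical condition under which these two facts contradict each other. For toric varieties it is an inequality of Poincar\'e type for functions on a union of great circles of the sphere.

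\smallskip

In Section \ref{sec-cones} we verify this condition for every smooth complete fan that contains twelve particular two-dimensional cones. They are small perturbations of twelve cones of the root system $A_3$, arranged so that both ends of each cone rest on the middle of other cones. The two theorems are deduced in Section \ref{sec-bundles}.

\smallskip

Let us mention some related work. The closest analogue of Theorem \ref{thm-main}(1) is the inequality $\Delta\geq 0$ of B\u{a}nic\u{a} and Le Potier \cite{BL} for vector bundles on non-algebraic compact surfaces, where the intersection form on the N\'eron--Severi group is negative semidefinite. Our use of the Harder--Narasimhan filtration and the Hodge index theorem follows the standard proof of Bogomolov's instability theorem \cite{Bo}, \cite[Section 7.3]{HL}. Fujino and Payne \cite{FP} found smooth complete toric threefolds without nontrivial nef line bundles, and our threefolds also have this property. Vector bundles on non-projective toric varieties, mainly singular ones, were studied by Payne \cite{Pa} and by Perling and Schr\"oer \cite{PS}. We do not address the algebraization of bundles of small rank on projective varieties, for which we refer to the survey \cite{ABH}.

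\section{A Bogomolov inequality without stability}\label{sec-criterion}

We work over $\C$, and all varieties are separated. On a complete variety holomorphic and algebraic vector bundles are the same \cite[Expos\'e XII, Th\'eor\`eme 4.4]{SGA1}, and we call them simply vector bundles. Throughout this section $\pi:Y\rightarrow X$ is a birational morphism of smooth complete threefolds with $Y$ projective. We denote by $N^1(Y)$ the real vector space of divisor classes modulo numerical equivalence. For $H\in N^1(Y)$ we consider the quadratic form
\begin{align*}
q_H(D)=D^2\cdot H
\end{align*}
on $N^1(Y)$. If $H$ is ample, then by the Hodge index theorem $q_H$ is nondegenerate and has exactly one positive eigenvalue.

\subsection{Admissible functionals}

\begin{definition}
A linear functional $\Gamma:N^1(Y)\rightarrow\R$ is \textit{admissible} if
\begin{align*}
\Gamma\left(\frac{c_1(F)}{\rk F}-\frac{c_1(\pi^*E)}{\rk E}\right)\leq 0
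\end{align*}
for every vector bundle $E$ on $X$ and every nonzero saturated subsheaf $F\subseteq\pi^*E$.
\end{definition}

A sum of admissible functionals is clearly admissible.

\begin{proposition}\label{prop-criterion}
Let $H$ be an ample divisor on $Y$ and let $\Gamma$ be an admissible functional with $\Gamma(H)\geq 0$. Assume that $q_H$ is negative definite on $\ker\Gamma$. Then there is a constant $\kappa>0$ such that for every vector bundle $E$ of rank $r$ on $X$ we have
\begin{align}\label{eq-strong}
\frac{1}{r}\,\Delta(\pi^*E)\cdot H\ \geq\ \kappa\sum_{i=1}^s r_i(\mu_i-\mu)^2.
\end{align}
Here $\mu$ is the slope of $\pi^*E$ with respect to $H$, and $r_i$ and $\mu_i$ are the ranks and slopes of its Harder--Narasimhan factors.
\end{proposition}

\begin{proof}
Since $q_H(H)>0$, we have $\Gamma(H)\neq 0$. After rescaling $H$ and $\Gamma$ by positive real numbers we may assume that $H^3=\Gamma(H)=1$. On the hyperplane $H^{\perp}=\{\eta:\eta\cdot H^2=0\}$ the formula $|\eta|^2=-q_H(\eta)$ defines a Euclidean norm. Let $\theta$ be the norm of the restriction of $\Gamma$ to $H^{\perp}$. We claim that $\theta<1$. Otherwise there is $\eta\in H^{\perp}$ with $|\eta|\leq 1$ and $\Gamma(\eta)=1$. Then $H-\eta$ is a nonzero element of $\ker\Gamma$ with $q_H(H-\eta)=1-|\eta|^2\geq 0$, contrary to the assumption.

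\smallskip

Let $0=F_0\subset F_1\subset\cdots\subset F_s=\pi^*E$ be the Harder--Narasimhan filtration with respect to slope. The factors $G_i=F_i/F_{i-1}$ are torsion free and semistable. We write
\begin{align*}
\xi_i=\frac{c_1(G_i)}{r_i}-\frac{c_1(\pi^*E)}{r}=m_iH+\eta_i,\qquad \eta_i\in H^{\perp},
\end{align*}
so that $m_i=\mu_i-\mu$ and $m_1>\cdots>m_s$. Define $M,K\geq 0$ by
\begin{align*}
M^2=\sum_i r_im_i^2,\qquad K^2=\sum_i r_i|\eta_i|^2.
\end{align*}
The subsheaves $F_k$ are saturated, so the numbers $S_k=\sum_{i\leq k}r_i\Gamma(\xi_i)$ are nonpositive, and $S_s=0$. Summation by parts gives
\begin{align*}
\sum_{i=1}^s r_im_i\Gamma(\xi_i)=\sum_{k=1}^{s-1}(m_k-m_{k+1})S_k\leq 0.
\end{align*}
Since $\Gamma(\xi_i)=m_i+\Gamma(\eta_i)$, it follows that
\begin{align*}
M^2\leq\theta\sum_i r_i\,|m_i|\,|\eta_i|\leq\theta MK,
\end{align*}
and therefore $M\leq\theta K$.

\smallskip

We have $\Delta=c_1^2-2r\ch_2$. By the additivity of the Chern character and the relation $\sum r_i\xi_i=0$,
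\begin{align*}
\frac{\Delta(\pi^*E)}{r}=\sum_i\frac{\Delta(G_i)}{r_i}-\sum_i r_i\xi_i^2.
\end{align*}
Bogomolov's inequality \cite[Theorem 7.3.1]{HL} states that $\Delta(G)\cdot H\geq 0$ for every torsion free slope semistable sheaf $G$. Hence
\begin{align*}
\frac1r\,\Delta(\pi^*E)\cdot H\geq-\sum_i r_i\,q_H(\xi_i)=K^2-M^2\geq(1-\theta^2)K^2\geq(1-\theta^2)M^2,
\end{align*}
which is \eqref{eq-strong}.
\end{proof}

\subsection{The toric case}\label{subsec-toric}

Now suppose that $X$ and $Y$ are the toric varieties of smooth complete fans $\Sigma$ and $\Sigma'$ in a lattice $N$ of rank three, and that $\Sigma'$ refines $\Sigma$. To an invariant real divisor $D=\sum d_{\rho}D_{\rho}$ on $Y$ we associate the function $f_D:N_{\R}\rightarrow\R$ that is linear on the cones of $\Sigma'$ and takes the value $d_{\rho}$ at the primitive generator of each ray $\rho$. This identifies $N^1(Y)$ with the space of such functions modulo linear functions. With this sign convention $D$ is nef if and only if $f_D$ is convex.

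\begin{lemma}\label{lem-admissible}
Let $\sigma$ be a two-dimensional cone of $\Sigma$ with primitive generators $a$ and $b$. Then the functional
\begin{align*}
\Gamma_{\sigma}(D)=f_D(a)+f_D(b)-f_D(a+b)
\end{align*}
is admissible. It vanishes on classes pulled back from $X$ and is nonnegative on nef classes.
\end{lemma}

\begin{proof}
The function of a pulled back class is linear on $\sigma$, and the function of a nef class is convex and positively homogeneous. This proves the last sentence. It remains to show that $\Gamma_{\sigma}(c_1(F))\leq 0$ for a saturated subsheaf $F\subseteq\pi^*E$. Let $f$ be the function of an invariant divisor representing $\det F$.

\smallskip

Let $a=v_0,v_1,\dots,v_{m+1}=b$ be the generators of the consecutive rays of $\Sigma'$ in $\sigma$, with relations $v_{i-1}+v_{i+1}=k_iv_i$ for $1\leq i\leq m$. The open subset of $X$ defined by $\sigma$ is $\C^2\times\C^*$. Its preimage in $Y$ is $S\times\C^*$, where $S\rightarrow\C^2$ is a toric modification with exceptional curves $C_1,\dots,C_m$. For every $t\in\C^*$ we have
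\begin{align}\label{eq-degree}
\deg\big(\det F|_{C_i\times\{t\}}\big)=f(v_{i-1})+f(v_{i+1})-k_if(v_i).
\end{align}

The quotient $\pi^*E/F$ is torsion free, so $F$ is a subbundle away from a closed subset $Z\subset Y$ of codimension at least two. The resulting map $\det F\rightarrow\bigwedge^{\rk F}\pi^*E$ extends over $Y$ and vanishes nowhere outside $Z$. The divisor $C_i\times\C^*$ is not contained in $Z$, so this map is nonzero on $C_i\times\{t\}$ for some $t$. This curve is contracted by $\pi$, so the target is trivial on it, and the degree \eqref{eq-degree} is nonpositive. As this holds for all $i$, the function $f$ is concave on $\sigma$. By homogeneity, $f(a+b)\geq f(a)+f(b)$.
\end{proof}

We also need a formula for $q_H$ for certain nef classes $H$. Fix a Euclidean metric on $N_{\R}$. For a plane $W\subset N_{\R}$ and a continuous, positively homogeneous, piecewise linear function $f$, we put
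\begin{align*}
I_W(f)=\int\big(f^2-(f')^2\big),
\end{align*}
where the integral is over the unit circle of $W$, and both the integral and the derivative are taken with respect to arc length. A linear function $\ell$ satisfies $\ell''+\ell=0$ on the circle, so integration by parts shows that $I_W(f+\ell)=I_W(f)$.

\smallskip

Suppose that $W$ is a union of cones of $\Sigma'$. A primitive character that vanishes on $W$ then defines a morphism $Y\rightarrow\PP^1$. Its fiber $Y_W$ over $1$ is a nef divisor. It is the smooth projective toric surface with lattice $N\cap W$ whose fan consists of the cones of $\Sigma'$ in $W$, and the restriction of $D$ to $Y_W$ is given by the function $f_D|_W$.

\begin{lemma}\label{lem-formula}
In this situation $D^2\cdot Y_W=\covol(N\cap W)\,I_W(f_D)$ for all $D\in N^1(Y)$.
\end{lemma}

\begin{proof}
Both sides are quadratic forms in $D$, so we may assume that $D$ is ample. Then $f_D|_W$ is the support function of a polygon, whose Euclidean area is $\frac12I_W(f_D)$ by the classical formula for the area of a convex body. The self-intersection of $D|_{Y_W}$ is twice this area divided by the covolume of the lattice dual to $N\cap W$.
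\end{proof}

\section{Twelve cones}\label{sec-cones}

In this section we construct a toric threefold to which Proposition \ref{prop-criterion} applies. The first two subsections use no algebraic geometry.

\subsection{The configuration}

Let $N=\{x\in\Z^4:\sum x_i=0\}$ be the root lattice of type $A_3$, with the standard metric scaled so that the twelve roots $e_i-e_j$ have length one. Each of the four planes $\{x_l=0\}$ contains six roots, which cut its unit circle into arcs of length $\pi/3$. Two of these planes meet in the line spanned by a root, and every root lies in exactly two of them.

\smallskip

Let $\mathcal A$ be the set of the twelve even permutations of $(1,2,3,4)$. For $\tau=(i,j,k,l)\in\mathcal A$ we put
\begin{align*}
a_{\tau}=e_i-e_k,\qquad b_{\tau}=e_k-e_j,\qquad w_{\tau}=e_l-e_k.
\end{align*}
These three vectors form a basis of $N$. The cone $\sigma_{\tau}=\Cone(a_{\tau},b_{\tau})$ spans the plane $W_{\tau}=\{x_l=0\}$ and has angle $2\pi/3$. We call $a_{\tau}$ and $b_{\tau}$ its \textit{ends} and the root $a_{\tau}+b_{\tau}=e_i-e_j$ its \textit{middle}.

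\smallskip

For fixed $l$ the three possible triples $(i,j,k)$ are cyclic shifts of each other. The corresponding three cones tile the plane $\{x_l=0\}$, and their ends are the negatives of their middles. If $(i,j,k,l)$ is even, then so is $(j,i,l,k)$. Thus the root $e_i-e_j$ is the middle of one cone in the plane $\{x_l=0\}$ and is an end of two cones in the plane $\{x_k=0\}$. This has two consequences.
\begin{itemize}
\item Of any two distinct cones $\sigma_{\tau}$, at least one has relative interior disjoint from the other cone. This is clear if they lie in the same plane. Otherwise they have at most one ray in common, which is spanned by a root, and this root is not the middle of both.
\item For every real function $x$ on the set of roots,
\begin{align}\label{eq-sum}
\sum_{\tau\in\mathcal A}\big(x(a_{\tau})+x(b_{\tau})-x(a_{\tau}+b_{\tau})\big)=\sum_{\rho\text{ a root}}x(\rho).
\end{align}
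\end{itemize}

The cones $\sigma_{\tau}$ do not form a fan, so we shorten and tilt them slightly. For an integer $n\geq 2$ we define
\begin{align*}
a_{\tau,n}=n^2a_{\tau}+nb_{\tau}+w_{\tau},\qquad b_{\tau,n}=na_{\tau}+(n^2+1)b_{\tau}+w_{\tau}.
\end{align*}
Let $\sigma_{\tau,n}=\Cone(a_{\tau,n},b_{\tau,n})$, and let $W_{\tau,n}$ be the plane spanned by this cone.

\begin{lemma}\label{lem-fan}
Each pair $a_{\tau,n},b_{\tau,n}$ is a part of a basis of $N$. For all sufficiently large $n$, any two of the twelve cones $\sigma_{\tau,n}$ meet only at the origin.
\end{lemma}

\begin{proof}
In the basis $a_{\tau},b_{\tau},w_{\tau}$, two of the $2\times2$ minors of the pair are $n^2-n$ and $n-n^2-1$. They are coprime, which proves the first claim.

\smallskip

Take $\tau\neq\tau'$, ordered so that $\sigma_{\tau'}$ does not meet the relative interior of $\sigma_{\tau}$. In this proof we measure distances in a fixed polyhedral norm, so that the distance to $\sigma_{\tau'}$ is a continuous, homogeneous, piecewise linear function. It is positive on the relative interior of $\sigma_{\tau}$. Therefore there is $\delta>0$ such that
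\begin{align*}
\dist(sa_{\tau}+tb_{\tau},\sigma_{\tau'})\geq\delta\min(s,t)\qquad\text{for all }s,t\geq0.
\end{align*}
A vector $v$ of norm one in $\sigma_{\tau,n}$ has the form $sa_{\tau}+tb_{\tau}+uw_{\tau}$ with
\begin{align*}
nu\leq s,t\leq(n^2+1)u,\qquad s+t\geq n^2u.
\end{align*}
Hence $n^2u$ is bounded above and below by positive constants independent of $n$ and $v$. It follows that $\dist(v,\sigma_{\tau'})\geq c/n$ for some $c>0$ and all large $n$. If $v$ also lies in $\sigma_{\tau',n}$, then the same description for $\tau'$ gives $\dist(v,\sigma_{\tau'})\leq C/n^2$ for a constant $C$. These bounds are incompatible for large $n$.
\end{proof}

\subsection{A Poincar\'e inequality}

For a continuous, positively homogeneous, piecewise linear function $f$ on $N_{\R}$ we put
\begin{align*}
\Gamma_n(f)&=\sum_{\tau\in\mathcal A}\big(f(a_{\tau,n})+f(b_{\tau,n})-f(a_{\tau,n}+b_{\tau,n})\big),\\
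Q_n(f)&=\sum_{\tau\in\mathcal A}I_{W_{\tau,n}}(f).
\end{align*}
Neither expression changes when a linear function is added to $f$. We will compare $Q_n$ with a quadratic form on the graph $\mathcal G$ whose vertices are the twelve roots and whose edges are the twenty-four arcs of length $\pi/3$ described above. This is the graph of the cuboctahedron, in which $e_i-e_j$ is adjacent to $e_i-e_k$, $e_i-e_l$, $e_k-e_j$ and $e_l-e_j$.

\begin{lemma}\label{lem-graph}
Let $x$ be a real function on the roots with $\sum_{\rho}x(\rho)=0$. Then
\begin{align*}
\sum_{\{\rho,\rho'\}\text{ an edge of }\mathcal G}\big(4x(\rho)x(\rho')-x(\rho)^2-x(\rho')^2\big)\leq0,
\end{align*}
and equality holds only if $x$ is the restriction of a linear function.
\end{lemma}

\begin{proof}
Let $A$ be the adjacency matrix of $\mathcal G$. Every vertex has valence four, so the sum equals $2\,x^{\top}(A-2)x$. Viewing $e_i-e_j$ as an edge from a vertex $i$ to a vertex $j'$ identifies $\mathcal G$ with the line graph of $K_{4,4}$ minus a perfect matching, which is the graph of the cube. Let $B$ be the $8\times12$ vertex-edge incidence matrix of the cube. Then $B^{\top}B=A+2$, while $BB^{\top}-3$ is the adjacency matrix of the cube, with eigenvalues $3,1,-1,-3$ of multiplicities $1,3,3,1$. Therefore $A$ has eigenvalues $4,2,0,-2$ of multiplicities $1,3,3,5$. The constants have eigenvalue $4$. The four neighbors of a root $\rho$ add up to $2\rho$, so the linear functions fill the eigenspace with eigenvalue $2$. The lemma follows.
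\end{proof}

\begin{proposition}\label{prop-poincare}
The following holds for all sufficiently large $n$. If $\Gamma_n(f)=0$ and $Q_n(f)\geq0$, then there is a linear function on $N_{\R}$ that agrees with $f$ on all twelve planes $W_{\tau,n}$.
\end{proposition}

\begin{proof}
Suppose that there are counterexamples $f_n$ for infinitely many $n$. The planes $W_{\tau,n}$ converge to $W_{\tau}$, so we can choose rotations $R_{\tau,n}$ that converge to the identity and take $W_{\tau}$ to $W_{\tau,n}$. Let $S_{\tau}$ be the unit circle of $W_{\tau}$, and let $\mathbb S$ be the disjoint union of these twelve circles. It contains three copies of each of the four great circles. Let $g_n$ be the function on $\mathbb S$ that equals $f_n\circ R_{\tau,n}$ on $S_{\tau}$.

\smallskip

After subtracting a linear function from $f_n$, we may assume that $g_n$ is orthogonal in $L^2(\mathbb S)$ to the function $(\ell\circ R_{\tau,n})_{\tau}$ for every linear $\ell$ on $N_{\R}$. Since $f_n$ is a counterexample, $g_n\neq0$, and we normalize it so that $\int g_n^2=1$. The inequality $Q_n(f_n)\geq0$ says that $\int(g_n')^2\leq1$. Hence a subsequence of the $g_n$ converges uniformly, and weakly in the Sobolev space $H^1(\mathbb S)$, to a function $g=(g_{\tau})_{\tau}$. The limit satisfies
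\begin{align}\label{eq-limit}
\int_{\mathbb S}g^2=1,\qquad\int_{\mathbb S}\big(g^2-(g')^2\big)\geq0,\qquad\int_{\mathbb S}g\ell=0\quad\text{for all linear }\ell.
\end{align}

We claim that $g$ has a well-defined value at each root $\rho$. Suppose that $W_{\tau}$ and $W_{\tau'}$ are the two different planes through $\rho$. They are transversal, so there are unit vectors $\rho_n\in W_{\tau,n}\cap W_{\tau',n}$ that converge to $\rho$. By uniform convergence,
\begin{align*}
g_{\tau}(\rho)=\lim f_n(\rho_n)=g_{\tau'}(\rho).
\end{align*}
This holds for all three choices of $\tau$ and all three choices of $\tau'$. Thus the six circles through $\rho$ give the same value, which we denote by $x(\rho)$. The vectors $a_{\tau,n}/n^2$, $b_{\tau,n}/n^2$ and their sum lie in $W_{\tau,n}$ and converge to the unit vectors $a_{\tau}$, $b_{\tau}$ and $a_{\tau}+b_{\tau}$. We divide the equation $\Gamma_n(f_n)=0$ by $n^2$, pass to the limit and use \eqref{eq-sum} to get
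\begin{align*}
\sum_{\rho}x(\rho)=0.
\end{align*}

The roots cut $\mathbb S$ into $72$ arcs, three for each edge of $\mathcal G$. Consider one of them, parametrized by $t\in[0,\pi/3]$, and let $y$ and $z$ be the values of $g$ at its endpoints. On this arc we write $g=h+u$, where
\begin{align*}
h(t)=\frac{y\sin(\pi/3-t)+z\sin t}{\sin(\pi/3)}
\end{align*}
is the restriction of a linear function and $u$ vanishes at the endpoints. Integration by parts, using $h''=-h$, gives
\begin{align*}
\int\big(g^2-(g')^2\big)=\frac{4yz-y^2-z^2}{\sqrt3}+\int\big(u^2-(u')^2\big).
\end{align*}
By Wirtinger's inequality $\int(u')^2\geq9\int u^2$, so the last integral is at most $-8\int u^2$. We sum over all arcs and apply Lemma \ref{lem-graph}. In view of the inequality in \eqref{eq-limit}, all the functions $u$ vanish and $x$ is the restriction of a linear function $\ell$. Therefore $g=\ell$ on $\mathbb S$. This contradicts the two equalities in \eqref{eq-limit}.
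\end{proof}

\subsection{Construction of the threefold}\label{subsec-construction}

We fix $n$ so large that Lemma \ref{lem-fan} and Proposition \ref{prop-poincare} hold. The cones $\sigma_{\tau,n}$ and their faces form a smooth fan. Every fan is a subfan of a complete fan \cite{Su,EI}, and every fan has a smooth refinement that contains all of its smooth cones and induces a projective morphism \cite[Theorem 11.1.9]{CLS}. Thus there is a smooth complete fan $\Sigma$ that contains the twelve cones $\sigma_{\tau,n}$. We let $X$ be the toric variety of any such fan.

\smallskip

Next, we subdivide $\Sigma$ by the twelve planes $W_{\tau,n}$. By the toric Chow lemma \cite[Theorem 6.1.18]{CLS} and resolution of singularities, the result has a refinement $\Sigma'$ whose toric variety $Y$ is smooth and projective. We obtain a morphism $\pi:Y\rightarrow X$ as in Section \ref{subsec-toric}. By Lemma \ref{lem-admissible}, the functional
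\begin{align*}
\Gamma(D)=\Gamma_n(f_D)=\sum_{\tau\in\mathcal A}\Gamma_{\sigma_{\tau,n}}(D)
\end{align*}
is admissible and is nonnegative on ample classes.

\begin{proposition}\label{prop-definite}
There is an ample divisor $H$ on $Y$ such that $q_H$ is negative definite on $\ker\Gamma$.
\end{proposition}

\begin{proof}
Each plane $W_{\tau,n}$ is a union of cones of $\Sigma'$. Let $Y_{\tau}\subset Y$ be the corresponding surface, and consider the nef class
\begin{align*}
H_0=\sum_{\tau\in\mathcal A}\frac{Y_{\tau}}{\covol(N\cap W_{\tau,n})}.
\end{align*}
Lemma \ref{lem-formula} gives $q_{H_0}(D)=Q_n(f_D)$. By Proposition \ref{prop-poincare}, the form $q_{H_0}$ is negative semidefinite on $\ker\Gamma$, and every class in
\begin{align*}
R=\{D\in\ker\Gamma:\ q_{H_0}(D)=0\}
\end{align*}
restricts to zero on each $Y_{\tau}$.

\smallskip

Let $H_1$ be an ample class. If $W_{\tau,n}\neq W_{\tau',n}$, then $Y_{\tau}$ and $Y_{\tau'}$ are different irreducible surfaces through the identity of the torus, so they meet in a nonzero effective curve. Since all $Y_{\tau}$ are nef and the twelve planes are not all equal, it follows that $q_{H_1}(H_0)>0$. For $D\in R$ we have $D\cdot H_0\cdot H_1=0$. By the Hodge index theorem, $q_{H_1}$ is negative definite on $R$.

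\smallskip

On the unit sphere of $\ker\Gamma$, with respect to any norm, $q_{H_1}$ is thus negative on an open neighborhood of $R$. Outside this neighborhood $q_{H_0}$ is bounded above by a negative constant. Hence for small $\epsilon>0$ the form $q_{H_0}+\epsilon q_{H_1}$ of the ample class $H_0+\epsilon H_1$ is negative definite on $\ker\Gamma$. This condition is open and is preserved by positive scaling, so it also holds for some ample divisor $H$.
\end{proof}

\section{Vector bundles on the threefold}\label{sec-bundles}

We keep the notation of Section \ref{subsec-construction}.

\begin{theorem}\label{thm-main}
There exist a smooth complete toric threefold $X$ and a class $\alpha\in H^2(X,\Z)$ with the following properties.
\begin{enumerate}
\item Every holomorphic vector bundle $E$ on $X$ satisfies $\Delta(E)\cdot\alpha\geq 0$.
\item Equality holds if and only if $E\cong L^{\oplus r}$ for a line bundle $L$.
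\item The holomorphic vector bundles on $X$ with given rank and Chern classes form a bounded family.
\end{enumerate}
\end{theorem}

\begin{proof}
We take $H$ as in Proposition \ref{prop-definite} and put $\alpha=\pi_*H$. By the projection formula $\Delta(E)\cdot\alpha=\Delta(\pi^*E)\cdot H$, so (1) follows from Proposition \ref{prop-criterion}.

\smallskip

The discriminant of $L^{\oplus r}$ is zero. Conversely, suppose that $\Delta(E)\cdot\alpha=0$. By \eqref{eq-strong} the bundle $\pi^*E$ is slope semistable, and hence so is $B=\mathcal End(\pi^*E)$, see \cite[Theorem 3.1.4]{HL}. We have $c_1(B)=0$ and $\ch_2(B)\cdot H=-\Delta(\pi^*E)\cdot H=0$. A semistable bundle with these two properties is an iterated extension of stable bundles with vanishing Chern classes \cite[Theorem 2]{Si}, and the latter come from unitary representations of the fundamental group \cite{UY}. Since $Y$ is simply connected and $H^1(Y,\cO_Y)=0$, the bundle $B$ is trivial. Then $\mathcal End(E)=\pi_*B$ is trivial as well. Restriction to a fiber therefore identifies the algebra of global endomorphisms of $E$ with the algebra of $r\times r$ matrices. The matrix units split $E$ into $r$ isomorphic line bundles, which proves (2).

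\smallskip

If the rank and the Chern classes of $E$ are fixed, then the Hilbert polynomial of $\pi^*E$ is fixed, and its maximal slope $\mu_1$ is bounded above by \eqref{eq-strong}. Torsion free sheaves with fixed Hilbert polynomial and bounded maximal slope form a bounded family \cite[Theorem 3.3.7]{HL}. So all the bundles $\pi^*E$ occur as fibers of one coherent sheaf on $Y\times T$, with $T$ of finite type. By generic flatness and noetherian induction we may replace $T$ by a finite stratification over which the direct image of this sheaf on $X\times T$ commutes with passage to fibers. Since $\pi_*\pi^*E=E$, this proves (3).
\end{proof}

\begin{theorem}\label{thm-nonalg}
Let $X$ be as in Theorem \ref{thm-main} and let $L$ be a nontrivial line bundle on $X$.
\begin{enumerate}
\item For every $r\geq 2$ there is a topological vector bundle of rank $r$ on $X$ with $K$-theory class $r+2-[L]-[L^{-1}]$, and it admits no holomorphic structure.
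\item For every Jouanolou device $p:J\rightarrow X$ and every $r\geq 3$ there is an algebraic vector bundle of rank $r$ on $J$ that is not isomorphic to the pullback of a vector bundle on $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\lambda=c_1(L)$. The bundle $L\oplus\cO_X$ has discriminant $-\lambda^2$, and by the Krull--Schmidt theorem it is not a sum of two isomorphic line bundles. Hence $\lambda^2\cdot\alpha<0$ by Theorem \ref{thm-main}. A bundle of rank $r$ with $c_1=0$ and $c_2=\lambda^2$ has discriminant $2r\lambda^2$. So no holomorphic bundle on $X$, of any rank, has these Chern classes.

\smallskip

Choose a topological bundle $V'$ of rank at least three such that $V'\oplus L\oplus L^{-1}$ is trivial. Its total Chern class is $(1-\lambda^2)^{-1}=1+\lambda^2$. On a closed manifold of real dimension six, a complex bundle has a nowhere vanishing section if its rank is greater than three, or if its rank is three and $c_3=0$. Therefore $V'$ is the sum of a bundle $V$ of rank two and a trivial bundle. The bundles $V\oplus\C^{r-2}$ have the required $K$-theory class and have $c_1=0$ and $c_2=\lambda^2$. This proves (1).

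\smallskip

Since $J$ is affine, there is an algebraic bundle $P'$ on $J$ of rank at least three such that $P'\oplus p^*L\oplus p^*L^{-1}$ is trivial. The map $p$ is an $\mathbb A^1$-weak equivalence onto a threefold, so $J$ has $\mathbb A^1$-cohomological dimension at most three. On a smooth affine variety with this property every bundle of rank greater than three splits off a trivial line bundle \cite[Theorem 1]{AF}. Thus $P'$ is the sum of a bundle $P$ of rank three and a trivial bundle. The map $p^*$ is an isomorphism on singular cohomology. If $P\oplus\cO_J^{\oplus(r-3)}$ were isomorphic to $p^*E$, we would have $c_1(E)=0$ and $c_2(E)=\lambda^2$, which is impossible. This proves (2).
\end{proof}

\begin{example}
By Theorem \ref{thm-main}(2), a holomorphic bundle on $X$ with $c_1=c_2=0$ is trivial, because the Picard group of $X$ is the torsion free group $H^2(X,\Z)$. Now let $E$ be any nontrivial holomorphic bundle, for instance the tangent bundle, and let $E'$ be a topological bundle such that $E\oplus E'$ is topologically trivial. Then $E'$ has no holomorphic structure. Indeed, otherwise $E$ would be a direct summand of a holomorphically trivial bundle on a complete variety, and so it would be trivial.
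\end{example}

\begin{example}
For $d>3$ we can pull back the bundles of Theorem \ref{thm-nonalg} to $X\times\PP^{d-3}$, or to the product of $J$ with a Jouanolou device of $\PP^{d-3}$. Restriction to a fiber over the second factor shows that both phenomena occur on smooth complete toric varieties of every dimension $d\geq3$.
\end{example}

\begin{remark}
The inequality of Theorem \ref{thm-main}(1) holds for the same fan over an algebraically closed field of characteristic $p>0$. By Langer \cite[Theorems 2.7 and 3.2]{La}, the Harder--Narasimhan factors of a sufficiently high Frobenius pullback of $\pi^*E$ are strongly semistable, and strongly semistable sheaves satisfy Bogomolov's inequality. The proof of Proposition \ref{prop-criterion} therefore applies to a Frobenius pullback of $E$, whose discriminant is a positive multiple of $\Delta(E)$.
\end{remark}

We conclude by comparing our results with the quasi-projective case.

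\begin{remark}\label{rmk-projective}
Let $E$ be a vector bundle on a quasi-projective variety. For large $m$ there are exact sequences of vector bundles
\begin{align*}
0\rightarrow E_1\rightarrow\cO(-m)^{\oplus s}\rightarrow E\rightarrow0,\qquad
0\rightarrow\cO(-m)\rightarrow\cO^{\oplus t}\rightarrow E_2\rightarrow0,
\end{align*}
and they give $st-[E]=[E_1\oplus E_2^{\oplus s}]$. Thus every class in the Grothendieck group of vector bundles is represented by a bundle once a large enough trivial class is added. In particular Theorem \ref{thm-nonalg}(1) has no projective analogue in large rank. Since smooth complete curves and surfaces are projective, the dimension of $X$ is the smallest possible. Theorem \ref{thm-main}(3) has no projective analogue either: already on $\PP^1$ the bundles $\cO(m)\oplus\cO(-m)$ have the same Chern classes and do not form a bounded family.
\end{remark}

\end{document}
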